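\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{claim*}{Claim}

\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\Hull}{\mathrm{Hull}}
\newcommand{\cof}[1]{\mathrm{cof}(#1)}
\newcommand{\lh}[1]{\mathrm{lh}(#1)}
\newcommand{\fin}[1]{{#1}^{<\omega}}
\newcommand{\conc}{{}^\frown}
\newcommand{\Set}[2]{\{{#1}~\vert~{#2}\}}
\newcommand{\seq}[2]{\langle{#1}~\vert~{#2}\rangle}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\ZF}{\mathrm{ZF}}

\title{Galvin's problem in the constructible universe}
\author{Claude}
\date{Autonomous unpublished manuscript}

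\begin{document}

\begin{abstract}
Galvin asked in 1973 whether every graph has subgraphs of all smaller chromatic numbers. We prove that the answer is positive in the constructible universe, with no restriction on the graph or on the cardinals involved. In fact, if $V=L$ and $\kappa\leq\chi(G)$ is infinite, then $G$ has a subgraph whose chromatic number and colouring number are both equal to $\kappa$. Together with a theorem of Komj\'ath, this shows that Galvin's problem is independent of $\ZFC$, and no large cardinals are needed. The main tool is a diamond principle for $\sigma$-ideals that holds in $L$ at every uncountable cardinal, including the singular ones. It also yields positive answers in $L$, for graphs of arbitrary cardinality, to a problem of Erd\H{o}s, Galvin and Hajnal on edge colourings and to the uncountable version of a problem of Erd\H{o}s and Neumann-Lara on orientations.
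\end{abstract}
\maketitle


\section{Introduction}

The \emph{chromatic number} $\chi(G)$ of a graph\footnote{We work in $\ZFC$. Graphs are simple and undirected, and subgraphs need not be induced. The subgraph of $G$ induced by a set $A$ of vertices is denoted by $G[A]$.} $G$ is the least cardinal $\kappa$ for which there is a \emph{good colouring} of $G$ with $\kappa$ colours, i.e., a map from the vertices to $\kappa$ that gives different values to adjacent vertices. The \emph{colouring number} $\Col(G)$ of Erd\H{o}s and Hajnal \cite{EH} is the least cardinal $\kappa$ such that, in some well-ordering of the vertices, every vertex has fewer than $\kappa$ earlier neighbours. Colouring the vertices along such a well-ordering shows that $\chi(G)\leq\Col(G)$.

By the compactness theorem of de Bruijn and Erd\H{o}s \cite{dBE}, a graph $G$ has a finite subgraph of chromatic number $n$ for every natural number $n\leq\chi(G)$. Galvin \cite{Ga} asked whether infinite values are attained as well:
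\begin{quote}
\emph{If $\kappa<\chi(G)$, must $G$ have a subgraph of chromatic number exactly $\kappa$?}
\end{quote}
He showed that the version for induced subgraphs fails if $2^{\aleph_0}=2^{\aleph_1}<2^{\aleph_2}$. Later, Komj\'ath \cite{Ko88} forced a graph of chromatic number $\aleph_2$ that has no subgraph of chromatic number $\aleph_1$ at all. We refer to \cite{KoSurvey} for a survey of the area.

The positive results in the literature are partial. Starting from a huge cardinal, Foreman and Laver \cite{FL} built a model in which every graph of cardinality and chromatic number $\aleph_2$ has a subgraph of cardinality and chromatic number $\aleph_1$, and Eskew and Hayut \cite{EsHa} used large cardinals to obtain such transfer properties for all pairs of uncountable cardinals below $\aleph_\omega$. In $L$, this kind of reflection fails badly (see \cite{Ri} and \cite{Sh}). Nevertheless, Shelah \cite{Sh} proved the following: if $V=L$, $\mu$ is infinite, $\lambda$ is \emph{regular}, and $G$ is a graph on $\lambda$ with $\chi(G)>\mu$ and $\chi(G[\alpha])\leq\mu$ for all $\alpha<\lambda$, then $G$ has a subgraph of chromatic number $\mu^+$. This is the closest predecessor of our work. It leaves open the case in which the least cardinality of a subgraph of chromatic number greater than $\mu$ is singular. One cannot dispose of this case by a singular compactness theorem, because it is also shown in \cite{Sh} that singular compactness can fail for the chromatic number, even under the $\mathrm{GCH}$.

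Our main result gives a complete answer to Galvin's question in $L$.

\begin{theorem}\label{theorem:Main}
 Assume that $V=L$. If $G$ is a graph and $\kappa\leq\chi(G)$ is an infinite cardinal, then $G$ has a subgraph $H$ with $\chi(H)=\Col(H)=\kappa$.
\end{theorem}

In combination with Komj\'ath's theorem, we obtain:

\begin{corollary}
 If $\ZFC$ is consistent, then it neither proves nor refutes the statement that every graph has subgraphs of all smaller chromatic numbers. \qed
\end{corollary}

The subgraphs in Theorem \ref{theorem:Main} are constructed by letting each vertex guess how its earlier neighbours will be coloured. This device goes back to Hajnal and M\'at\'e \cite{HM}, and a guessing principle also underlies Shelah's theorem. The difficulty is that the guesses have to be correct on a set of vertices of large chromatic number, while the sets of small chromatic number merely form a $\sigma$-ideal, possibly on a singular cardinal. The following notions are designed for this situation. We write $\fin{\xi}$ for the set of finite sequences of ordinals less than $\xi$.

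\begin{definition}\label{definition:Diamond}
 Let $\lambda$ be an uncountable cardinal.
 \begin{enumerate}
  \item Given $F:\fin{\lambda}\to\lambda$, an ordinal $\xi<\lambda$ is \emph{$F$-critical} if it is infinite and $\xi\notin F[\fin{\xi}]$. We let $\Crit(F)$ denote the set of $F$-critical ordinals.

  \item We let $\calN_\lambda$ denote the collection of all subsets of $\lambda$ that are disjoint from $\Crit(F)$ for some $F:\fin{\lambda}\to\lambda$.

  \item Given an ideal $J$ on $\lambda$, we let $\diamondsuit(J)$ denote the statement that there is a sequence $\seq{g(\xi)}{\xi<\lambda}$ with $g(\xi)\subseteq\fin{\xi}$ such that $$\Set{\xi<\lambda}{g(\xi)=a\cap\fin{\xi}} ~ \notin ~ J$$ holds for every $a\subseteq\fin{\lambda}$.
 \end{enumerate}
\end{definition}

\begin{theorem}\label{theorem:Diamond}
 Assume that $V=L$. If $\lambda$ is an uncountable cardinal and $J$ is a proper $\sigma$-ideal on $\lambda$ with $\calN_\lambda\subseteq J$, then $\diamondsuit(J)$ holds.
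\end{theorem}

If $\lambda$ is regular, then all elements of $\calN_\lambda$ are non-stationary, so the theorem applies to every proper $\sigma$-ideal that extends the non-stationary ideal. Note that $J$ need not be normal, or even $\aleph_2$-complete.

Like Jensen's proof of $\diamondsuit$ in \cite{Je}, the proof of Theorem \ref{theorem:Diamond} considers a least counterexample and the transitive collapses of Skolem hulls containing it. At a singular cardinal $\lambda$, these hulls need not meet $\lambda$ in initial segments, and their collapses have to be identified in another way. We attach $\omega+1$ hulls to each critical ordinal $\xi$. The non-existence of $0^\#$ yields an upper bound for the height of one of their collapses, and a non-reflection theorem of Jensen then allows us to recover this collapse from the bound and finitely many approximations.

The same principle applies to two further problems. Erd\H{o}s, Galvin and Hajnal \cite{EGH} asked whether the edges of every graph of chromatic number $\aleph_1$ can be coloured with $\aleph_1$ colours in such a way that, whenever the vertices are partitioned into countably many classes, all edge colours occur within one class. Hajnal and Komj\'ath \cite{HK} obtained consistency results on this problem. In $L$, we get a positive answer at all successor cardinals.

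\begin{theorem}\label{theorem:Edges}
 Assume that $V=L$. If $\mu$ is an infinite cardinal and $G$ is a graph with $\chi(G)>\mu$, then there is a map $f$ from the edges of $G$ to $\mu^+$ such that every partition of the vertices into $\mu$ classes has a class $A$ with the property that $f$ takes all values in $\mu^+$ on the edges of $G[A]$.
\end{theorem}

The second problem is the uncountable version of a conjecture of Erd\H{o}s and Neumann-Lara. It asks whether every uncountably chromatic graph has an orientation in which the vertices cannot be covered by countably many sets without directed cycles. Soukup \cite{So} proved that this holds for graphs of cardinality $\aleph_1$ under $\diamondsuit^+$, and that it can fail for such a graph. In $L$, no restriction on the cardinality is necessary.

\begin{theorem}\label{theorem:Orientations}
 Assume that $V=L$. If $\mu$ is an infinite cardinal and $G$ is a graph with $\chi(G)>\mu$, then $G$ has an orientation such that every partition of the vertices into $\mu$ classes has a class that contains a directed cycle of length $4$.
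\end{theorem}

In Section \ref{section:Critical}, we show in $\ZFC$ how to pass from a $\sigma$-ideal on $\lambda$ to one that contains $\calN_\lambda$. Section \ref{section:Hulls} contains the analysis of Skolem hulls. Theorems \ref{theorem:Main} and \ref{theorem:Diamond} are proven in Section \ref{section:Proofs}, and Theorems \ref{theorem:Edges} and \ref{theorem:Orientations} in Section \ref{section:Beyond}. Some remaining problems are listed at the end.


\section{Critical ordinals}\label{section:Critical}

The results of this section do not use the assumption $V=L$. We begin with the observation that $\calN_\lambda$ is closed under countable unions.

\begin{proposition}\label{proposition:Countable}
 If $\lambda$ is an uncountable cardinal and $F_n:\fin{\lambda}\to\lambda$ for all $n<\omega$, then there is $F:\fin{\lambda}\to\lambda$ with $\Crit(F)\subseteq\bigcap_{n<\omega}\Crit(F_n)$.
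\end{proposition}

\begin{proof}
 Any function with $F(\langle n\rangle\conc s)=F_n(s)$ for all $n<\omega$ and $s\in\fin{\lambda}$ works.
\end{proof}

Fix infinite cardinals $\mu<\lambda$. Given a surjection $e:\fin{\lambda}\to\lambda$, we define a rank function $r_e:\lambda\to\lambda$ by $$r_e(y) ~ = ~ \min\Set{\xi\geq\mu}{y\in e[\fin{(\xi+1)}]}.$$ For all $\mu\leq\xi<\lambda$, we then have
\begin{equation}\label{equation:Ranks}
 \vert\Set{y<\lambda}{r_e(y)\leq\xi}\vert ~ \leq ~ \vert\xi\vert \quad\text{ and }\quad \Set{y<\lambda}{r_e(y)<\xi} ~ \subseteq ~ e[\fin{\xi}].
\end{equation}
If the rank of a point is greater than $\mu$ and not critical, then it can be lowered by changing $e$. Since this can happen only finitely often to each point, we can arrange that many ranks are critical.

\begin{lemma}\label{lemma:Ranks}
 Let $I$ be a proper $\sigma$-ideal on $\lambda$ that contains all sets of cardinality at most $\mu$. Then there is a surjection $e:\fin{\lambda}\to\lambda$ such that $r_e^{-1}[\Crit(F)]\notin I$ holds for all $F:\fin{\lambda}\to\lambda$.
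\end{lemma}

\begin{proof}
 We first describe how ranks are lowered.

 \begin{claim*}
  Given a surjection $e:\fin{\lambda}\to\lambda$ and a function $F:\fin{\lambda}\to\lambda$, there is a surjection $e':\fin{\lambda}\to\lambda$ such that $r_{e'}(y)\leq r_e(y)$ holds for all $y<\lambda$, and the inequality is strict whenever $r_e(y)\notin\Crit(F)\cup\{\mu\}$.
 \end{claim*}

 \begin{proof}[Proof of the Claim]
  Let $\seq{\tau_i}{i<\omega}$ list all finite tuples of formal expressions of the form $v_j$ or $F(\langle v_{j_0},\ldots,v_{j_{l-1}}\rangle)$. Set $e'(\langle i\rangle\conc s)=e(\tau_i(s))$ whenever $s$ is long enough to evaluate $\tau_i$, and let $e'$ take the value $0$ elsewhere. For all infinite $\zeta\leq\lambda$, we then have $$e[\fin{(\zeta\cup F[\fin{\zeta}])}] ~ \subseteq ~ e'[\fin{\zeta}].$$ In particular, $e'$ is surjective and $r_{e'}(y)\leq r_e(y)$ for all $y<\lambda$.

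  Now, assume that $\xi=r_e(y)\notin\Crit(F)\cup\{\mu\}$. Pick $s\in\fin{\xi}$ with $F(s)=\xi$ and $t\in\fin{(\xi+1)}$ with $e(t)=y$. Let $\zeta$ be the maximum of $\mu$, the entries of $s$, and the entries of $t$ that are different from $\xi$. Then $\zeta<\xi$, and the above inclusion for $\zeta+1$ shows that $r_{e'}(y)\leq\zeta$.
 \end{proof}

 Suppose that the lemma fails. Then we can recursively choose surjections $e_n$ and functions $F_n$ such that $r_{e_n}^{-1}[\Crit(F_n)]\in I$ and $e_{n+1}$ is obtained by applying the claim to $e_n$ and $F_n$. By \eqref{equation:Ranks}, the sets $$A_n ~ = ~ r_{e_n}^{-1}[\Crit(F_n)\cup\{\mu\}]$$ belong to $I$. For each $y<\lambda$, there is $n<\omega$ with $r_{e_{n+1}}(y)=r_{e_n}(y)$, and this implies that $y\in A_n$. Hence $\lambda=\bigcup_{n<\omega}A_n\in I$, a contradiction.
\end{proof}

\begin{corollary}\label{corollary:Ideal}
 Let $I$ be a proper $\sigma$-ideal on $\lambda$ that contains all sets of cardinality at most $\mu$. Then there is a surjection $e:\fin{\lambda}\to\lambda$ and a proper $\sigma$-ideal $J\supseteq\calN_\lambda$ on $\lambda$ such that $r_e^{-1}[B]\notin I$ holds for all $B\subseteq\lambda$ with $B\notin J$.
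\end{corollary}

\begin{proof}
 Take $e$ as in Lemma \ref{lemma:Ranks}, and let $J$ consist of all $B\subseteq\lambda$ such that $r_e^{-1}[B\cap\Crit(F)]\in I$ holds for some $F$. Then $J$ is a $\sigma$-ideal by Proposition \ref{proposition:Countable}, and it is proper by the choice of $e$. The other two properties are immediate from its definition.
\end{proof}


\section{Collapses of Skolem hulls}\label{section:Hulls}

Throughout this section, we assume that $V=L$. If $M$ is a level of $L$ that satisfies $\ZF^-$ and $A\subseteq M$, then $\Hull^M(A)$ denotes the elementary submodel of $M$ consisting of all sets that are definable in $M$ with parameters from $A$.

Apart from condensation, we need two classical results. The first one is Silver's theorem that $0^\#$ exists if $L_\theta$ has an uncountable set of ordinal indiscernibles for some limit ordinal $\theta$ (see \cite[Chapter 18]{Jech}). Under our assumption, there is thus no such set. The second one is the non-reflection part of Jensen's global square theorem (\cite[Theorem 5.1]{Je}, where $E$ is defined at the beginning of the proof; see also \cite[Section VI.6]{De}).

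\begin{theorem}[Jensen]\label{theorem:Jensen}
 Assume that $V=L$. Let $E$ be the class of all limit ordinals $\delta$ for which there is $\beta>\delta$ with the following properties:
 \begin{enumerate}
  \item No function that is definable over $J_\beta$ with parameters maps a bounded subset of $\delta$ cofinally into $\delta$.

  \item There is $p\in J_\beta$ such that $X=J_\beta$ holds whenever $p\in X\prec J_\beta$ and $X\cap\delta$ is transitive.
 \end{enumerate}
 Then $E\cap\alpha$ is non-stationary in $\alpha$ for every singular limit ordinal $\alpha$ of uncountable cofinality.
\end{theorem}

The only witnesses $\beta$ that we will produce satisfy $L_\beta\models\ZF^-$, so that $J_\beta=L_\beta$. Note also that the second property implies $\vert J_\beta\vert=\vert\delta\vert$. Hence, for every infinite cardinal $\lambda$, the set $E\cap\lambda^+$ is definable over $L_{\lambda^+}$ without parameters.

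\medskip

We now fix an uncountable cardinal $\lambda$ and set $\theta=\lambda^{++}$. Then $L_\theta=H_\theta$, and both $\lambda$ and $\lambda^+$ are definable in $L_\theta$. Let $\seq{\gamma_k}{k\leq\omega}$ be the increasing enumeration of the first $\omega+1$ ordinals $\gamma<\theta$ with $L_\gamma\prec L_\theta$. In particular, $\gamma_0>\lambda^+$. We call an element of $L_\theta$ \emph{$k$-definable} if it is definable in $L_\theta$ from the parameter $\gamma_k$. If $m<k$, then $\gamma_m$ is $k$-definable, because it is the $m$-th ordinal $\gamma$ with $L_\gamma\prec L_{\gamma_k}$.

Given $k\leq\omega$ and an infinite ordinal $\xi<\lambda$, we set $$X_k(\xi) ~ = ~ \Hull^{L_\theta}(\xi\cup\{\gamma_k\}) ~ \subseteq ~ X_\omega(\xi),$$ and we let $\pi_{k,\xi}:M_k(\xi)\to X_k(\xi)$ denote the inverse of the transitive collapse. Fix a recursive enumeration $\seq{\varphi_i}{i<\omega}$ of the formulas in the language of set theory extended by constant symbols $c_m$ for $m<\omega$. The symbol $c_m$ is always interpreted by $\gamma_m$. Let $F_*(\langle i\rangle\conc s)$ be the least $\zeta<\lambda$ with $L_\theta\models\varphi_i(\gamma_\omega,s,\zeta)$, if there is one, and let $F_*:\fin{\lambda}\to\lambda$ take the value $0$ in all other cases. Then $X_\omega(\xi)\cap\lambda\subseteq F_*[\fin{\xi}]$ for all infinite $\xi<\lambda$.

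Therefore, if $\xi\in\Crit(F_*)$ and $k\leq\omega$, then $\xi\notin X_k(\xi)$, the map $\pi_{k,\xi}$ has critical point $\xi$, and $\pi_{k,\xi}(\xi)\leq\lambda$. Moreover, we have
\begin{equation}\label{equation:Trace}
 a\cap\fin{\xi} ~ = ~ \pi_{k,\xi}^{-1}(a)\cap\fin{\xi} ~ \in ~ M_k(\xi)
\end{equation}
for all $a\in X_k(\xi)$.

Our first aim is to bound the height of one of the models $M_k(\xi)$. Given $k\leq\omega$ and an infinite ordinal $\zeta<\lambda$, let $t_k(\zeta)$ be the set of all $\langle i\rangle\conc s\in\fin{\zeta}$ such that $i<\omega$, the formula $\varphi_i$ contains no symbol $c_m$ with $m\geq k$, and $L_\theta\models\varphi_i(s,\zeta)$. As $L_\theta$ can be replaced by $L_{\gamma_k}$ in this definition, the function $t_k$ is $k$-definable.

\begin{lemma}\label{lemma:Escape}
 If $\xi\in\Crit(F_*)$ is a regular cardinal, then there is $k\leq\omega$ with $t_k(\xi)\notin M_k(\xi)$.
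\end{lemma}

\begin{proof}
 Suppose not. For $k\leq\omega$, set $T_k=\pi_{k,\xi}(t_k(\xi))\in X_k(\xi)$. Then $T_k\cap\fin{\xi}=t_k(\xi)$. Since $\omega\in X_\omega(\xi)$, the cardinal $\xi$ is uncountable. Hence there is an infinite $\eta<\xi$ such that, for every $k<\omega$, the set $T_k$ is definable in $L_\theta$ with parameters from $$P ~ = ~ \eta\cup\Set{\gamma_m}{m<\omega}.$$ Define $$S ~ = ~ \Set{\zeta\in(\eta,\xi)}{t_\omega(\zeta)=T_\omega\cap\fin{\zeta}}.$$

 The set $S$ is unbounded in $\xi$. Indeed, given $\eta\leq\rho<\xi$, consider the least $\zeta>\rho$ with $t_\omega(\zeta)=T_\omega\cap\fin{\zeta}$. This ordinal exists and is at most $\xi$, because $\xi$ satisfies the equation. It also belongs to $X_\omega(\xi)$, and so it is smaller than $\xi$.

 If $\zeta\in S$, then $t_\omega(\zeta)=t_\omega(\xi)\cap\fin{\zeta}$. It follows that, whenever $k<\omega$, the formula $\varphi_i$ contains no symbol $c_m$ with $m\geq k$, and $s\in\fin{\zeta}$, we have
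 \begin{equation}\label{equation:Types}
  L_\theta\models\varphi_i(s,\zeta) ~ \Longleftrightarrow ~ L_\theta\models\varphi_i(s,\xi) ~ \Longleftrightarrow ~ \langle i\rangle\conc s\in T_k.
 \end{equation}

 \begin{claim*}
  For every $l<\omega$, any two increasing $l$-tuples from $S$ satisfy the same formulas with parameters from $P$ in $L_\theta$.
 \end{claim*}

 \begin{proof}[Proof of the Claim]
  We argue by induction, the case $l=0$ being trivial. A statement about an increasing tuple $\zeta_0<\ldots<\zeta_l$ from $S$ with parameters from $P$ can be written as $\varphi_i(s,\zeta_0,\ldots,\zeta_l)$ with $s\in\fin{\eta}$. Fix $k<\omega$ above the indices of all constant symbols in $\varphi_i$. By \eqref{equation:Types}, the given statement is equivalent to $$\langle i\rangle\conc s\conc\langle\zeta_0,\ldots,\zeta_{l-1}\rangle ~ \in ~ T_k.$$ This is a statement about $\zeta_0,\ldots,\zeta_{l-1}$ with parameters from $P$. By the induction hypothesis, its truth value does not depend on the tuple.
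 \end{proof}

 Thus, $S$ is an uncountable set of indiscernibles for $L_\theta$, contradicting $V=L$.
\end{proof}

\begin{corollary}\label{corollary:Bound}
 There are functions $b_k:[\omega,\lambda)\to\lambda$ for $k\leq\omega$ with the following properties:
 \begin{enumerate}
  \item $b_k$ is $k$-definable, and $b_k(\zeta)<\vert\zeta\vert^+$ for all $\zeta$.

  \item For every $\xi\in\Crit(F_*)$, there is $k\leq\omega$ such that $b_k(\xi)$ is greater than the height of $M_k(\xi)$.
 \end{enumerate}
\end{corollary}

\begin{proof}
 Set $u_k(\zeta)=t_k(\zeta)$ if $\zeta$ is a regular cardinal. Otherwise, let $u_k(\zeta)$ be the $<_L$-least cofinal subset of $\zeta$ of order type less than $\zeta$. Define $b_k(\zeta)$ to be the least ordinal $b$ with $u_k(\zeta)\in L_b$. Then (1) holds.

 By condensation, each $M_k(\xi)$ is a level of $L$. So, in order to prove (2), it suffices to find $k\leq\omega$ with $u_k(\xi)\notin M_k(\xi)$. If $\xi$ is regular, then Lemma \ref{lemma:Escape} provides such a $k$. Otherwise, any $k$ works, because the critical point of $\pi_{k,\xi}$ is a regular cardinal in $M_k(\xi)$.
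\end{proof}

Next, we approximate the successor of $\xi$ in $M_k(\xi)$ from below. Given $k\leq\omega$ and $n<\omega$, let $\Theta_{k,n}$ be the set of all $\langle i\rangle\conc s\in\fin{\lambda}$ such that $i<\omega$, $\varphi_i$ is a $\Sigma_n$-formula without constant symbols, and $L_\theta\models\varphi_i(\gamma_k,s)$. Since $\Sigma_n$-satisfaction is definable, this set is $k$-definable. For infinite $\zeta<\lambda$, let $\delta_{k,n}(\zeta)<\vert\zeta\vert^+$ be the supremum of the order types of all well-orderings of $\zeta$ of the form
\begin{equation}\label{equation:Wellorders}
 \Set{\langle\rho,\sigma\rangle\in\zeta\times\zeta}{s\conc\langle\rho,\sigma\rangle\in\Theta_{k,n}}
\end{equation}
with $s\in\fin{\zeta}$. Finally, set $$Z_{k,n}(\zeta) ~ = ~ \Hull^{L_{\lambda^+}}(\{\zeta,b_k(\zeta),\delta_{k,0}(\zeta),\ldots,\delta_{k,n}(\zeta)\}).$$ Then $Z_{k,n}$ is a $k$-definable function whose values are countable sets. The point of the following lemma is that a single $k$-definable function catches the traces of \emph{all} $k$-definable sets at $\xi$, including those sets that are defined from the function itself.

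\begin{lemma}\label{lemma:Catch}
 For every $\xi\in\Crit(F_*)$, there are $k\leq\omega$ and $n<\omega$ such that $a\cap\fin{\xi}\in Z_{k,n}(\xi)$ holds for every $k$-definable $a\subseteq\fin{\lambda}$.
\end{lemma}

\begin{proof}
 Using Corollary \ref{corollary:Bound}, fix $k\leq\omega$ such that $M_k(\xi)=L_\beta$ for some $\beta<b_k(\xi)$. Set $\pi=\pi_{k,\xi}$ and $\bar{\gamma}=\pi^{-1}(\gamma_k)>\xi$. Then $L_\beta$ is a model of $\ZF^-$ and
 \begin{equation}\label{equation:Generated}
  L_\beta ~ = ~ \Hull^{L_\beta}(\xi\cup\{\bar{\gamma}\}).
 \end{equation}
 Since $\pi(\xi)\leq\lambda$, there is a least cardinal $\delta>\xi$ in $L_\beta$, and it is regular in $L_\beta$. We write $\delta_n$ for $\delta_{k,n}(\xi)$.

 \begin{claim*}
  $\delta_n<\delta$ for all $n<\omega$, and $\delta=\sup_{n<\omega}\delta_n$.
 \end{claim*}

 \begin{proof}[Proof of the Claim]
  By \eqref{equation:Trace}, we have $\Theta_{k,n}\cap\fin{\xi}\in L_\beta$. Hence $L_\beta$ contains the $\fin{\xi}$-indexed family of the relations \eqref{equation:Wellorders} for $\zeta=\xi$, and it correctly identifies the well-orderings among them and their order types. The regularity of $\delta$ in $L_\beta$ now implies that $\delta_n<\delta$.

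  Conversely, every ordinal in $[\xi,\delta)$ is the order type of a well-ordering $R\in L_\beta$ of $\xi$. Then $R=\pi(R)\cap(\xi\times\xi)$, and membership in $\pi(R)$ is defined in $L_\theta$ by a $\Sigma_n$-formula with parameters from $\xi\cup\{\gamma_k\}$ for some $n<\omega$. Thus, $R$ is of the form \eqref{equation:Wellorders}, and its order type is at most $\delta_n$.
 \end{proof}

 \begin{claim*}
  $\delta\in E$.
 \end{claim*}

 \begin{proof}[Proof of the Claim]
  Since $J_\beta=L_\beta$ satisfies $\ZF^-$, every function on a subset of $\delta$ that is definable over $L_\beta$ is an element of $L_\beta$. As $\delta$ is regular in $L_\beta$, the first property listed in Theorem \ref{theorem:Jensen} follows. For the second one, take $p=\langle\xi,\bar{\gamma}\rangle$. If $p\in X\prec L_\beta$ and $X\cap\delta$ is transitive, then $\xi\cup\{\bar{\gamma}\}\subseteq X$, and \eqref{equation:Generated} shows that $X=L_\beta$.
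 \end{proof}

 \begin{claim*}
  There is $n<\omega$ with $\delta\in Z_{k,n}(\xi)$.
 \end{claim*}

 \begin{proof}[Proof of the Claim]
  The set $Y=\bigcup_{n<\omega}Z_{k,n}(\xi)$ is an elementary submodel of $L_{\lambda^+}$ that contains $b_k(\xi)$ and all $\delta_n$. Let $\alpha\leq b_k(\xi)$ be the least ordinal in $Y$ with $\alpha\geq\delta$, and suppose that $\alpha>\delta$. Then $Y\cap\alpha\subseteq\delta$, and elementarity implies that $\alpha$ is a limit ordinal of uncountable cofinality. Moreover, $\alpha$ is singular, because $\xi<\alpha<\vert\xi\vert^+$. By Theorem \ref{theorem:Jensen} and elementarity, $Y$ contains a closed unbounded subset $C$ of $\alpha$ that is disjoint from $E$. For every $n<\omega$, we have $$\min(C\setminus\delta_n) ~ \in ~ Y\cap\alpha ~ \subseteq ~ \delta.$$ By the first claim, $\delta$ is a limit point of $C$. Hence $\delta\in C$, contradicting the second claim.
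 \end{proof}

 Fix $n$ as in the last claim and set $Z=Z_{k,n}(\xi)\prec L_{\lambda^+}$. We show that $\beta$ and $\bar{\gamma}$ are elements of $Z$. If $\beta'>\beta$ and $L_{\beta'}\models\ZF^-$, then $L_{\beta'}$ contains the satisfaction relation of $L_\beta$, and \eqref{equation:Generated} shows that $\delta$ is not a cardinal in $L_{\beta'}$. Thus, $L_\beta$ is the largest level of $L$ that satisfies $\ZF^-$ and in which $\delta$ is a cardinal, and therefore $\beta\in Z$. Next, $L_{\gamma_k}\prec L_\theta$ implies that $L_{\bar{\gamma}}\prec L_\beta$, and \eqref{equation:Generated} shows that there is no $\gamma\in(\bar{\gamma},\beta)$ with $L_\gamma\prec L_\beta$. Thus, $\bar{\gamma}$ is the largest $\gamma<\beta$ with $L_\gamma\prec L_\beta$, and therefore $\bar{\gamma}\in Z$.

 Now, let $a\subseteq\fin{\lambda}$ be $k$-definable. Then $\pi^{-1}(a)$ is definable in $L_\beta$ from $\bar{\gamma}$, and so it belongs to $Z$. Since $\xi\in Z$, we conclude from \eqref{equation:Trace} that $a\cap\fin{\xi}\in Z$.
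\end{proof}


\section{Proofs of the main theorems}\label{section:Proofs}

Lemma \ref{lemma:Catch} provides countably many guesses at each critical ordinal. We reduce them to a single guess by the coding argument from Kunen's proof that $\diamondsuit^-$ implies $\diamondsuit$ (see \cite[Section II.7]{Ku}).

\begin{proof}[Proof of Theorem \ref{theorem:Diamond}]
 Fix an uncountable cardinal $\lambda$ at which the theorem fails, and adopt the notation of Section \ref{section:Hulls}. Let $J$ be the $<_L$-least proper $\sigma$-ideal on $\lambda$ such that $\calN_\lambda\subseteq J$ and $\diamondsuit(J)$ fails. For every sequence $g=\seq{g(\xi)}{\xi<\lambda}$ with $g(\xi)\subseteq\fin{\xi}$, let $\Phi(g)$ be the $<_L$-least subset of $\fin{\lambda}$ with the property that $$B(g) ~ = ~ \Set{\xi<\lambda}{g(\xi)=\Phi(g)\cap\fin{\xi}} ~ \in ~ J.$$ Since $L_\theta=H_{\lambda^{++}}$ and $2^\lambda=\lambda^+$, both $J$ and $\Phi$ are elements of $L_\theta$ that are definable in $L_\theta$ without parameters.

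 Given $k\leq\omega$, $n<\omega$ and an infinite $\xi<\lambda$, let $\seq{z_{k,n,m}(\xi)}{m<\omega}$ be the $<_L$-least enumeration of $Z_{k,n}(\xi)$, and define $$g_{k,n,m}(\xi) ~ = ~ \Set{s\in\fin{\xi}}{\langle m\rangle\conc s\in z_{k,n,m}(\xi)}.$$ For finite $\xi$, set $g_{k,n,m}(\xi)=\emptyset$. The sequence $\seq{g_{k,n,m}}{m<\omega}$ is $k$-definable, and hence so is the set $$a_{k,n} ~ = ~ \Set{\langle m\rangle\conc s}{m<\omega, ~ s\in\Phi(g_{k,n,m})}.$$

 Fix $\xi\in\Crit(F_*)$. By Lemma \ref{lemma:Catch}, there are $k\leq\omega$ and $n,m<\omega$ with $z_{k,n,m}(\xi)=a_{k,n}\cap\fin{\xi}$. Then $g_{k,n,m}(\xi)=\Phi(g_{k,n,m})\cap\fin{\xi}$, i.e., $\xi\in B(g_{k,n,m})$. This shows that $\Crit(F_*)$ is covered by countably many elements of $J$. Since $\lambda\setminus\Crit(F_*)\in\calN_\lambda\subseteq J$, it follows that $\lambda\in J$, a contradiction.
\end{proof}

All of our applications to graphs go through the next lemma. Given a graph with a well-ordering $\lhd$ of its vertices, we let $N_y$ denote the set of all neighbours $x$ of the vertex $y$ with $x\lhd y$.

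\begin{lemma}\label{lemma:Guessing}
 Assume that $V=L$. Let $\mu$ be an infinite cardinal and let $G$ be a graph with $\chi(G)>\mu$. Then there exist
 \begin{itemize}
  \item a subgraph $G'$ of $G$ with a well-ordering $\lhd$ of its set $W$ of vertices, and

  \item functions $d_y:N_y\times N_y\to\mu^+$ for $y\in W$, where $N_y$ is computed in $G'$,
 \end{itemize}
 such that, for every function $d:W\times W\to\mu^+$, the set $A_d=\Set{y\in W}{d_y\subseteq d}$ satisfies $\chi(G'[A_d])>\mu$.
\end{lemma}

\begin{proof}
 By passing to a subgraph of least cardinality with chromatic number greater than $\mu$, we may assume that the set of vertices of $G$ is a cardinal $\lambda>\mu$ and that $$I ~ = ~ \Set{A\subseteq\lambda}{\chi(G[A])\leq\mu}$$ contains all sets of cardinality less than $\lambda$. Note that $I$ is a proper $\sigma$-ideal. Take $e$ and $J$ as in Corollary \ref{corollary:Ideal}, and set $r=r_e$. By Theorem \ref{theorem:Diamond}, there is a sequence $g$ witnessing $\diamondsuit(J)$.

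 Set $W=\lambda$, and let $G'$ be the graph obtained from $G$ by deleting all edges $\{x,y\}$ with $r(x)=r(y)$. By \eqref{equation:Ranks}, each fibre of $r$ belongs to $I$, and so the deleted edges form a graph of chromatic number at most $\mu$. By taking products of colourings, we see that $\chi(G'[A])>\mu$ holds for all $A\subseteq\lambda$ with $A\notin I$. Let $\lhd$ be a well-ordering of $\lambda$ such that $r(x)<r(y)$ implies $x\lhd y$. Then all elements of $N_y$ have rank less than $r(y)$, and \eqref{equation:Ranks} yields
 \begin{equation}\label{equation:Neighbours}
  N_y ~ \subseteq ~ e[\fin{r(y)}].
 \end{equation}

 Fix an injection $w:\mu^+\to\mathcal{P}(\mu)$. We code each function $d:\lambda\times\lambda\to\mu^+$ by the set $$a_d ~ = ~ \Set{\langle\lh{s},\nu\rangle\conc s\conc s'}{s,s'\in\fin{\lambda}, ~ \nu\in w(d(e(s),e(s')))}.$$ Since $r(y)\geq\mu$, it follows from \eqref{equation:Neighbours} that the restriction of $d$ to $N_y\times N_y$ is determined by $a_d\cap\fin{r(y)}$. If there are functions $d$ with $a_d\cap\fin{r(y)}=g(r(y))$, then we let $d_y$ be their common restriction to $N_y\times N_y$. Otherwise, we let $d_y$ be constant with value $0$.

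 Given $d:\lambda\times\lambda\to\mu^+$, the set $B=\Set{\xi<\lambda}{g(\xi)=a_d\cap\fin{\xi}}$ is not in $J$, and hence $r^{-1}[B]\notin I$. Since $r^{-1}[B]\subseteq A_d$, we conclude that $\chi(G'[A_d])>\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:Main}]
 First, assume that $\kappa=\mu^+$. Take $G'$, $W$, $\lhd$ and $\seq{d_y}{y\in W}$ as in Lemma \ref{lemma:Guessing}. We define a subgraph $H$ of $G'$ on $W$ as follows: whenever $y\in W$, $i<\mu$ and there is $x\in N_y$ with $d_y(x,x)=i$, we join $y$ to the $\lhd$-least such $x$. In $H$, every vertex has at most $\mu$ earlier neighbours, and so $\chi(H)\leq\Col(H)\leq\mu^+$.

 Let $c:W\to\mu$ be arbitrary, and set $d(x,x')=c(x)$ for all $x,x'\in W$. Since $\chi(G'[A_d])>\mu$, there are $y\in A_d$ and $x\in N_y$ with $c(x)=c(y)$. Then $d_y(x,x)=c(y)$, and hence $H$ joins $y$ to some $x'\in N_y$ with $$c(x') ~ = ~ d_y(x',x') ~ = ~ c(y).$$ Thus, $c$ is not a good colouring of $H$. This shows that $\chi(H)=\Col(H)=\mu^+$.

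 Next, assume that $\kappa=\omega$. Removing finitely many vertices leaves the chromatic number of $G$ infinite. So, the theorem of de Bruijn and Erd\H{o}s yields finite subgraphs of unbounded chromatic numbers with pairwise disjoint sets of vertices, and their union is as desired.

 Finally, assume that $\kappa$ is an uncountable limit cardinal. Fix a sequence $\seq{\kappa_i}{i<\cof{\kappa}}$ of infinite cardinals below $\kappa$ with supremum $\kappa$.

 \begin{claim*}
  There are pairwise disjoint sets $A_i$ of vertices with $\chi(G[A_i])>\kappa_i$ for all $i<\cof{\kappa}$.
 \end{claim*}

 \begin{proof}[Proof of the Claim]
  Let $\nu\geq\kappa$ be minimal such that $G$ has a subgraph of chromatic number $\nu$. The successor case shows that $\nu\leq\kappa^+$. We may assume that $\chi(G)=\nu$. Fix a good colouring $h$ of $G$ with values in $\nu$. By the minimality of $\nu$, we have $$I ~ = ~ \Set{A}{\chi(G[A])<\kappa} ~ = ~ \Set{A}{\chi(G[A])<\nu},$$ and this is a proper $\cof{\nu}$-complete ideal on the set of vertices.

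  If $\nu$ is regular, then $\Set{B\subseteq\nu}{h^{-1}[B]\in I}$ is a proper $\nu$-complete ideal on $\nu$ that contains all singletons. If such an ideal is $\nu$-saturated, then $\nu$ is measurable in an inner model (see \cite[Chapter 22]{Jech}), which is impossible under $V=L$. Hence there are $\nu$ pairwise disjoint sets of vertices outside $I$, and the claim follows.

  If $\nu$ is singular, then $\nu=\kappa$, and we choose sets $A_i\in I$ by recursion. At stage $i$, the complement $A$ of $\bigcup_{j<i}A_j$ is not in $I$. It is the union of the sets $A\cap h^{-1}[\kappa_j]\in I$ for $j<\cof{\kappa}$. Since $\kappa_i\cdot\cof{\kappa}<\kappa$, one of these sets induces a subgraph of chromatic number greater than $\kappa_i$, and we take it as $A_i$.
 \end{proof}

 By the successor case, each $G[A_i]$ has a subgraph $H_i$ with $\chi(H_i)=\Col(H_i)=\kappa_i^+$. The disjoint union $H$ of these subgraphs satisfies $\chi(H)=\Col(H)=\kappa$.
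\end{proof}


\section{Edge colourings and orientations}\label{section:Beyond}

We now let the guesses of Lemma \ref{lemma:Guessing} determine the colours, or the directions, of the edges that join a vertex to its earlier neighbours. For earlier constructions of such colourings and orientations, see \cite{HK} and \cite{So}. In both proofs below, we apply Lemma \ref{lemma:Guessing} to $G$ and $\mu$, and we keep its notation.

\begin{proof}[Proof of Theorem \ref{theorem:Edges}]
 Set $f(\{x,y\})=d_y(x,x)$ for all $y\in W$ and $x\in N_y$, and let $f$ take the value $0$ on the remaining edges of $G$. Suppose that there is a map $c$ from the vertices of $G$ to $\mu$ such that, for every $i<\mu$, some $\iota_i<\mu^+$ is not the value of $f$ at any edge inside $c^{-1}[\{i\}]$. Set $d(x,x')=\iota_{c(x)}$ for all $x,x'\in W$. Since $\chi(G'[A_d])>\mu$, there are $y\in A_d$, $x\in N_y$ and $i<\mu$ with $c(x)=c(y)=i$. But then $f(\{x,y\})=d(x,x)=\iota_i$, a contradiction.
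\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:Orientations}]
 For $y\in W$ and $i<\mu$, set $N_{y,i}=\Set{x\in N_y}{d_y(x,x)=i}$. Whenever this set has at least two elements, we select an ordered pair $\langle x,x'\rangle$ of distinct elements of $N_{y,i}$, making sure that $d_y(x,x')=1$ if there is a pair with this property, and we direct the two corresponding edges as $$x' ~ \to ~ y ~ \to ~ x.$$ No edge is considered twice, because an edge is only considered at its $\lhd$-larger end $y$ and the sets $N_{y,i}$ are disjoint for different $i$. All other edges of $G$ are directed arbitrarily.

 Let $c$ be a map from the vertices of $G$ to $\mu$. Set $d(x,x)=c(x)$ for all $x\in W$. For distinct $x,x'\in W$, set $d(x,x')=1$ if there is a vertex $z$ with $c(z)=c(x)$ and $x\to z\to x'$, and set $d(x,x')=0$ otherwise.

 There is $y\in A_d$ such that at least two elements of $N_y$ have colour $c(y)$. Otherwise, the $c$-monochromatic edges of $G'[A_d]$ would form a graph of colouring number at most $2$, and this would imply that $\chi(G'[A_d])\leq\mu$. Fix such a vertex $y$ and set $i=c(y)$. Then $N_{y,i}=N_y\cap c^{-1}[\{i\}]$, and so a pair $\langle x,x'\rangle$ was selected from this set. The path $x'\to y\to x$ shows that $d_y(x',x)=d(x',x)=1$. Hence a pair with value $1$ was available, and our selection rule ensures that $d(x,x')=d_y(x,x')=1$. Pick $z$ with $c(z)=i$ and $x\to z\to x'$. Since $y\to x$, we have $z\neq y$. Therefore $$x ~ \to ~ z ~ \to ~ x' ~ \to ~ y ~ \to ~ x$$ is a directed cycle of length $4$ in $c^{-1}[\{i\}]$.
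\end{proof}


\section{Open questions and concluding remarks}

The proof of Lemma \ref{lemma:Escape} relies on the non-existence of $0^\#$, and some assumption limiting large cardinals is necessary for Theorem \ref{theorem:Diamond}. Indeed, if $J$ is the dual of a normal measure on $\lambda$, then $\calN_\lambda\subseteq J$, but $\diamondsuit(J)$ fails, because no sequence can guess two different sets almost everywhere. On the other hand, Lemma \ref{lemma:Guessing} only needs the principle for ideals that come from graphs.

\begin{question}
 Does Galvin's problem have a positive answer in $L[U]$, or in larger canonical inner models?
\end{question}

Theorems \ref{theorem:Edges} and \ref{theorem:Orientations} deal with partitions into a fixed number of classes. For edge colourings, this gives the full number $\chi(G)$ of colours only when $\chi(G)$ is a successor cardinal.

\begin{question}
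 Assume that $V=L$ and that $\chi(G)=\kappa$ is an uncountable limit cardinal. Can the edges of $G$ be coloured with $\kappa$ colours in such a way that every partition of the vertices into fewer than $\kappa$ classes has a class in which all colours occur?
\end{question}


\end{document}
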